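# A gapless intermediate phase in large-spin antiferromagnetic chains with uniaxial anisotropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the integer-spin chain $H=\sum_j[\mathbf S_j\cdot\mathbf S_{j+1}+D(S^z_j)^2]$. We prove that there is a constant $A$ such that, for $A/S\le D\le S^2/A$, the gap on a ring of length $L$ is $O(S^2/L)$, the transverse correlation decays no faster than a small power of the distance, and the string correlation tends to zero. The model therefore has an intermediate phase for every sufficiently large $S$. It is of XY type, and is not the string-ordered phase suggested by the Valence-Bond-Solid picture. The upper end of the range has the optimal order in $S$. Our constant is too large to reach $S=2$.

---

Haldane's prediction of a gap in integer-spin chains [1] has recently become a theorem for $S=1$ [2], and the gap is known to persist for certain values of the single-ion anisotropy [3]. The effect of this anisotropy on chains of higher spin has been debated since the early 1990s. In the present letter we determine it for large spin, for anisotropies from order $1/S$ up to order $S^2$.

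The debate goes back to the Valence-Bond-Solid (VBS) states of Affleck, Kennedy, Lieb and Tasaki [4]. For $S=1$ they carry a hidden order, detected by the large-$r$ limit of the den Nijs–Rommelse correlation [5]

$$\mathcal O(r)=\Big\langle S^z_0\exp\Big(i\pi\sum_{0\le k<r}S^z_k\Big)S^z_r\Big\rangle .\tag{1}$$

Kennedy and Tasaki [6] traced this order to a hidden $Z_2\times Z_2$ symmetry, and Oshikawa [7] extended their idea to all integer spins.

Oshikawa's conjecture concerns the Hamiltonian

$$H=\sum_j\big[\mathbf S_j\cdot\mathbf S_{j+1}+D(S^z_j)^2\big].\tag{2}$$

As $D$ grows, valence bonds should disappear one at a time. The chain should then cross $S-1$ gapped phases between the Haldane and large-$D$ phases, with string order in every other one. Oshikawa, Yamanaka and Miyashita [8] tested this for $S=2$ by Monte Carlo. They reported a small nonzero limit of (1) at $D=1.2$ and suggested that the phase diagram becomes more intricate as $S$ grows. They also noted that their data were hard to tell from a power law.

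The field theories of Haldane [1] and Schulz [9] point instead to a gapless XY phase, and later numerical work supports this. For $S=2$, density-matrix calculations found no string order [10], and level spectroscopy placed the XY phase at about $0.04<D<2.4$ [11]. The conjectured gapped phase was found only after adding exchange anisotropy [12] or a quartic single-ion term [13].

In this letter we prove that the XY picture is correct for large $S$. We know of no published proof that (2) is gapless on an interval of $D$ for any integer spin. The Lieb–Schultz–Mattis argument [14] does not apply to integer spin. Index theorems [15] can force a transition, but not an extended gapless phase.

The large-$D$ side is already under control. Yarotsky's theorem [16] gives a unique gapped ground state for small bounded perturbations of a gapped classical Hamiltonian, with a threshold independent of the single-site dimension. Applied to $2H/D$, it shows that (2) is gapped for $D\ge A'S^2$, with $A'$ an absolute constant.

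We work on a ring of even length $L$. For $D\ge0$ the ground state is unique and has total $S^z=0$ [17, Theorem 2.4]. Let $\Delta_L$ be the gap above it.

**Theorem.** *For every integer $p\ge1$ there are constants $A,r_0,C$, depending only on $p$, with the following property. If $S$ is a positive integer,*

$$A/S\le D\le S^2/A,\tag{3}$$

*and $r_0\le r\le L/100$, then*

$$\Delta_L\le CS^2/L,\tag{4}$$

$$(-1)^r\langle S^x_0S^x_r\rangle\ge \tfrac12S\,r^{-1/p},\tag{5}$$

$$|\mathcal O(r)|\le CS^2r^{-p},\qquad \Big|\Big\langle\exp\Big(i\pi\sum_{0\le k<r}S^z_k\Big)\Big\rangle\Big|\le Cr^{-p},\tag{6}$$

$$\Big\langle\Big(\sum_{0\le k<r}S^z_k\Big)^2\Big\rangle\ge\tfrac1{24}\log_2r.\tag{7}$$

Any fixed $D>0$ satisfies (3) once $S$ is large. The bounds (5)–(7) pass to every infinite-volume limit.

Following [5], we regard the world lines as an integer-valued surface, and we show that it is rough. This surface has bounded slopes and second-neighbor interactions. The roughness theorems we know [18,19] rely on planarity, correlation inequalities or analytic weights, and do not cover it. Instead we make the heights real, except on sparse defects, and remove the remaining integer constraints scale by scale.

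Removing constraints by deformations in nested annuli is the idea of Fröhlich and Spencer [18]; here it is carried out with positive probabilities. We also borrow the freezing of interactions used in cluster algorithms [20], the reconstruction view of roughness [21], the decomposition of sparse sets into islands [22], and Pfister's use of two opposite deformations [23].

Below, $C$ denotes constants depending at most on $p$. We put

$$\gamma=18(p+2),\qquad q=2\gamma+14,\qquad M=2^{6q+1}.$$

The other constants are chosen in this order: $b_0$ large, $r_0$ and $R$ large, $\varepsilon$ small, $\delta$ small, and $A$ large.

We start with an energy estimate. Rotate every second spin by $\pi$ about the $z$ axis. The ground state $\Omega$ then has nonnegative components in the $S^z$ basis. Write

$$m_j=S_j^z,\quad \lambda=\tfrac12S(S+1),\quad \kappa=\frac D{1+D},\quad T_j=S^x_jS^x_{j+1}+S^y_jS^y_{j+1}.$$

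Up to a constant, $H=\sum_jh_j$ with

$$h_j=2\lambda-T_j+m_jm_{j+1}+\tfrac D2(m_j^2+m_{j+1}^2).$$

In the unrotated variables, $h_j=\frac12(\mathbf S_j+\mathbf S_{j+1})^2+\frac D2(m_j^2+m_{j+1}^2)$ and

$$2\lambda-T_j=\tfrac12\big[(S^x_j+S^x_{j+1})^2+(S^y_j+S^y_{j+1})^2+m_j^2+m_{j+1}^2\big].$$

Hence

$$0\le\kappa(2\lambda-T_j)\le h_j,\qquad \tfrac D2m_j^2\le h_j.\tag{8}$$

Let $Le_0$ be the lowest eigenvalue of $\sum_jh_j$.

**Lemma 1.** *If $\lambda\ge1+D$, then $0\le e_0\le9\sqrt{\lambda(1+D)}$. For every set $B$ of bonds, $\sum_{j\notin B}h_j\ge Le_0-2|B|e_0$.*

*Proof.* Take the product state with single-site amplitudes proportional to $\cos(\pi m/2k)$ for $|m|<k$, where $k=\lceil(\lambda/(1+D))^{1/4}\rceil\le S$. It has $\langle m\rangle=\langle S^y\rangle=0$, $\langle m^2\rangle\le k^2$ and $\langle S^x\rangle\ge\sqrt{2\lambda-k^2}\cos(\pi/2k)$. Thus $e_0\le(1+D)k^2+\pi^2\lambda/(2k^2)$, which gives the first claim.

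Let $E(B)$ be the lowest eigenvalue of $\sum_{j\notin B}h_j$. In the unrotated variables, cut the ring through two opposite bonds and rotate one half by $\pi$ about the $y$ axis. The terms joining the halves become $-X\otimes X$, with the real matrices $X=S^x,iS^y,S^z$. Reflection positivity [24] therefore gives

$$E(B)\ge\tfrac12[E(B')+E(B'')].$$

Here $B'$ and $B''$ are the reflection-symmetric sets that agree with $B$ on one half or the other, cut bonds included. Since $|B'|+|B''|=2|B|$, the function $\Phi(B)=E(B)+2|B|e_0$ obeys the same inequality. So reflections of a minimizer of $\Phi$ are again minimizers.

On any two consecutive bonds, the indicator of $B$ has period two. Reflecting in the last bond of such a run extends its length from $l$ to $2l-1$, until it fills the ring. Hence some minimizer has period two. Either it is empty or $|B|\ge L/2$, and in both cases $\Phi\ge Le_0$. ∎

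Next we pass to world lines. Expand $\langle\Omega|e^{-2t_0H}|\Omega\rangle$ in powers of the $T_j$. This gives a probability measure on paths $m(t)$, $|t|\le t_0$, under which $m(0)$ has law $\Omega(m)^2$. Put a height on each bond $j=(j,j+1)$, so that $m_j$ is the height on bond $j$ minus that on bond $j-1$. The terms $S_j^+S_{j+1}^-$ and $S_j^-S_{j+1}^+$ make the height on bond $j$ jump up and down.

Apart from the two factors of $\Omega$, a path has weight $\exp[-\int\sum_j(m_jm_{j+1}+Dm_j^2)\,dt]$ times a factor for each jump. With $\alpha(m)=[1-m(m+1)/2\lambda]^{1/2}$, this factor is $\lambda\alpha(m_j)\alpha(m_{j+1}-1)$ for an up jump and $\lambda\alpha(m_j-1)\alpha(m_{j+1})$ for a down jump.

Set

$$\nu=\sqrt{\delta\lambda/(1+D)},\qquad\tau=\nu/\lambda .$$

Condition (3) gives $\kappa\nu\ge\sqrt{\delta A}/4$, so $\kappa\nu$ is as large as we wish. Lemma 1 gives $\tau e_0\le9$.

The *cell* $x=(j,i)$ is bond $j$ during the time $[i\tau,(i+1)\tau]$. Let $n_x$ be the height at its start, and let $N_x^\pm$ count its up and down jumps. On the lattice of cells we use the maximum norm, and $Q(x,\rho)$ is the box with center $x$ and radius $\rho$. Put $\Lambda=Q(0,20r)$ and take $t_0$ to be a multiple of $\tau$ larger than $30r\tau$. Everything outside $\Lambda$ will be held fixed, so we may regard $\Lambda$ as a subset of $\mathbb Z^2$.

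In each cell, list the up-jump times in random order and continue the list with infinitely many independent uniform times. Let $\omega$ consist of these lists, all down-jump times, and the heights outside $\Lambda$. Given $\omega$, the field $n$ determines the path: the up jumps of cell $(j,i)$ are the first $N^+=N^-+n_{j,i+1}-n_{j,i}$ entries of its list. The conditional law of $n$ is proportional to $\prod_xf_x(n)$, where

$$f_x(n)=\frac{\nu^{N_x^+}}{N_x^+!}\prod_{\text{jumps in }x}(\alpha\,\alpha)\;\exp\Big[-\int_{i\tau}^{(i+1)\tau}(m_jm_{j+1}+Dm_j^2)\,dt\Big].\tag{9}$$

We set $f_x=0$ if a jump count it uses is negative or if $m_j$ or $m_{j+1}$ leaves $[-S,S]$. The factor $f_x$ depends only on $\omega$ and on the differences $\nabla n_e$ along edges $e$ of $Q(x,1)$.

Call $x$ *flat* if $f_x(n')\ge(1-\varepsilon)f_x(n)$ whenever these differences are each changed by at most $R'=2R+2$.

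**Lemma 2.** *For every $V\subset\Lambda$, the probability that no site of $V$ is flat is at most $\varepsilon^{|V|}$.*

*Proof.* Call a cell good if $|N^\pm-\nu|\le\delta\nu$ and $\int m_j^2\,dt\le\tau\nu^2$. Suppose that $(j,i)$ and $(j\pm1,i)$ are good. Then $|m_j|$ and $|m_{j+1}|$ stay below $9\nu$ throughout the cell. The allowed changes of $n$ alter $N^+$ by at most $R'$, and alter $m_j(t)$ and $m_{j+1}(t)$ by at most $3R'$. For large $A$ we have $3R'\le\delta\nu$.

Since $\nu^2\le\delta\lambda$, on $|m|\le11\nu$ the function $\log\alpha$ has size $O(\nu^2/\lambda)$ and slope $O(\nu/\lambda)$. The logarithms of the three factors in (9) therefore change by at most

$$CR'\delta,\qquad CR'\nu^2/\lambda,\qquad CR'(1+D)\nu\tau .$$

Each is at most $CR'\delta$, so $(j,i)$ is flat for small $\delta$.

To bound the probability of bad cells, weight the paths by $\exp[s\sum_{x\in V}(N_x^+-\nu)]$ with $s=\pm\kappa\delta/2$. During each cell of $V$, this subtracts from $H$ the operator $\frac12(e^s-1)S^+_jS^-_{j+1}-s\lambda$. By (8), its Hermitian part satisfies

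$$(e^s-1-s)\lambda+\tfrac12(1-e^s)(2\lambda-T_j)\le s^2\lambda+h_j .$$

The norm of $e^{-\tau X}$ is at most $e^{-\tau x_0}$, where $x_0$ is the lowest eigenvalue of the Hermitian part of $X$. Applying this and Lemma 1 in each time slab gives

$$\mathbb E\exp\Big[s\sum_{x\in V}(N_x^+-\nu)\Big]\le e^{|V|(18+s^2\nu)} .$$

The same holds for $N^-$. Likewise, by (8), the exponential of $\sum_{x\in V}\frac D2\int m_j^2\,dt$ has expectation at most $e^{18|V|}$.

Note that $D\tau\nu^2=\kappa\delta\nu$. By Markov's inequality, all cells of $V$ are bad in the same one of the five possible ways with probability at most $\zeta^{|V|}$, where $\zeta=e^{18-\kappa\delta^2\nu/4}$.

Each non-flat site has one of three cells bad in one of five ways. Among the sites of $V$, at least $|V|/15$ share the same choice. The probability in the lemma is thus at most $(15\zeta^{1/15})^{|V|}$, which is below $\varepsilon^{|V|}$ for large $A$. ∎

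We now replace the integer surface by a real one. Put $u=n+U$, with $U_x$ independent and uniform on $[0,1)$ for $x\in\Lambda$, and $U_x=0$ outside. On each edge we observe

$$y_e=\nabla u_e+Z_e ,$$

where the $Z_e$ are independent, with density $w(z)\propto(1-z^2/R^2)^q$ on $|z|<R$.

Let $c_x$ be the infimum of $f_x(\lfloor u'\rfloor)$ over all $u'$ with $|y_e-\nabla u'_e|<R$ on the edges of $Q(x,1)$. It depends only on $\omega$ and $y$. Using independent uniform variables, declare $x\in\Lambda$ a *defect* with probability $1-c_x/f_x(n)$. At a flat site this probability is at most $\varepsilon$. Lemma 2 therefore gives

$$\mathbb P(\text{all sites of }V\text{ are defects})\le(2\varepsilon)^{|V|}.\tag{10}$$

Let $\mathcal D_0$ consist of the defects and all sites outside $\Lambda$.

To *freeze* an edge means to reveal $\nabla u_e$. To *pin* a site means to reveal $u_x$ modulo 1. Let $\mathcal F$ be the revealed information. Initially we reveal $\omega$, $y$ and $\mathcal D_0$, and we freeze and pin all of $Q(x,1)$ for each $x\in\mathcal D_0$.

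Let $\Gamma$ be the group of real functions $v$ that vanish outside $\Lambda$, have $\nabla v=0$ on frozen edges, and are integers at pinned sites. We shall modify $u$ and enlarge $\mathcal F$ while keeping two properties.

**(I)** The coset $u+\Gamma$ is $\mathcal F$-measurable. Given $\mathcal F$, the density of $u$ with respect to Haar measure on this coset is proportional to

$$W(u)=\prod_{e\text{ not frozen}}w(y_e-\nabla u_e).$$

On edges that are not frozen, $y_e-\nabla u_e$ equals the original $Z_e$.

**(II)** The original heights are an $\mathcal F$-measurable function $n(u)$ on the coset. It satisfies $n_z(u+v)=n_z(u)+v_z$ whenever $v\in\Gamma$ and $v_z\in\mathbb Z$.

Both hold initially. Indeed, at a site outside $\mathcal D_0$ the factor $f_x$ is replaced by the constant $c_x$. At a site of $\mathcal D_0$ the corresponding factor is fixed by the revealed data. Property (II) holds with $n(u)=\lfloor u\rfloor$. Further freezing or pinning preserves both properties.

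For $a\in\Gamma$ put

$$J(u,a)=\sum_{e\text{ not frozen}}\frac{(\nabla a_e)^2}{(R-|y_e-\nabla u_e|)^2}.$$

Write $J_e$ for the terms of this sum. Since $w(z)\propto(R-z)^q(R+z)^q$,

$$\frac{W(u+ta)W(u-ta)}{W(u)^2}\ge\prod_e(1-t^2J_e)^{2q}\qquad\text{if all }t^2J_e\le1.\tag{11}$$

Call $a$ *soft* at $u$ if $J(u,a)\le1/(4qM^2)$.

**Lemma 3.** *Let $a\in\Gamma$ be nonzero and $\mathcal F$-measurable. Condition on $\mathcal F$ and on the line $u+\mathbb Za$. The position $t\in\mathbb Z$ on this line has a log-concave law $G(t)$. The soft positions form an interval, and each has $G(t)\le1/M$.*

*Proof.* Along the real line, $W$ is log-concave and $J$ is convex. At a soft position, (11) gives $G(t+s)G(t-s)\ge\frac12G(t)^2$ for $s=1,\dots,M$. Hence $G(t+s)+G(t-s)\ge G(t)$, and summing over $s$ gives the bound. ∎

The next lemma describes one attempt to remove an integer constraint.

**Lemma 4.** *Let $Q'\subset Q\subset\Lambda$ be boxes. Suppose that $Q'$ is frozen and pinned and that $Q$ has no other pinned site. Let $a\in\Gamma$ be $\mathcal F$-measurable, equal to 1 on $Q'$, and zero on the boundary layer of $Q$ and outside $Q$. Then we can modify $u$ in $Q$ and enlarge $\mathcal F$ so that (I) and (II) hold and $Q$ is frozen, with one of two outcomes: no site of $Q$ is pinned (success), or all are (failure).*

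*The event that $a$ is soft and the attempt fails has conditional probability at most $2/M$, and it is measurable after the attempt.*

*Proof.* Put $u'=u+sa$, with $s$ uniform on $[0,1)$. The group $\Gamma+\mathbb Ra$ is obtained from $\Gamma$ by deleting the pins in $Q'$. On its coset, $s$ is a function of $u'$, read off from $u'$ modulo 1 in $Q'$. The density of $u'$ is proportional to $W(u'-sa)$.

Declare success with probability

$$\min_{0\le s'\le1}W(u'-s'a)\,\big/\,W(u),$$

and then reveal the outcome and $\nabla u'$ in $Q$. On success the density of $u'$ is proportional to the minimum. Its factors from $Q$ depend only on the revealed gradients, so (I) holds with no pins in $Q$. On failure we also pin $Q$. This reveals $s$, and again the factors from $Q$ are constant. In that case $\nabla u$ in $Q$ is known, so it is known whether $a$ was soft.

The new height function is $n(u'-s(u')a)$. Let $v$ belong to the new group, so that it is constant on $Q$. Adding $v$ to $u'$ changes $u$ by an element of $\Gamma$ that agrees with $v$ outside $Q$. It agrees with $v$ everywhere if the constant is an integer. This proves (II).

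By log-concavity, the success probability at position $t$ on the line is at least $\min\{G(t-1),G(t+1)\}/G(t)$. A soft failure therefore has probability at most

$$\sum_{t\text{ soft}}\big[(G(t)-G(t-1))_++(G(t)-G(t+1))_+\big].$$

Since $G$ is unimodal, each of the two sums is at most $\max_{t\text{ soft}}G(t)\le1/M$. ∎

We organize the attempts in stages, with scales

$$b_{k+1}=b_k^{3/2},\qquad\ell_k=b_k^6,\qquad\text{so that }\ell_{k+1}=b_k^9.$$

At stage $k$, an *island* is a nonempty subset of $\mathcal D_k$ of diameter at most $\ell_k$ whose distance from the rest of $\mathcal D_k$ exceeds $b_k^8$. Distinct islands are disjoint. The *center* $x$ of an island is its lexicographically first site, and its *box* is $Q(x,b_k^7)$. This box lies inside $\Lambda$, because the exterior remains in $\mathcal D_k$ and meets no island. We obtain $\mathcal D_{k+1}$ by deleting the islands on which an attempt succeeds.

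Let $d_k(z,z')$ be the least length of a lattice path from $z$ to $z'$, where edges inside island boxes of stages $j<k$ have length 0 and all others have length 1.

**Lemma 5.** $d_k(z,z')\ge\frac12(|z-z'|-\ell_k)$.

*Proof.* We prove the bound with $\theta_k=\prod_{j<k}(1-5/b_j)$ in place of $\frac12$. For large $b_0$ we have $\theta_k\ge\frac12$. The case $k=0$ is clear.

Write $b=b_k$, and suppose $|z-z'|>b^9$, since otherwise there is nothing to prove. A shortest path for $d_{k+1}$ may be taken to visit each stage-$k$ box in a single stretch. If it visits $l$ boxes, removing these stretches leaves $l+1$ pieces. Let $t$ be the sum of their end-to-end distances.

The boxes are at least $b^8/2$ apart, so $l\le1+2t/b^8$. Consequently

$$|z-z'|\le t+2lb^7\le(1+4/b)t+2b^7 .$$

By induction, the pieces have total length at least

$$\theta_k[t-(l+1)b^6]\ge\theta_k[(1-2/b^2)t-2b^6]\ge\theta_k(1-5/b)(|z-z'|-b^9).\qquad∎$$

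For an integer $\rho\ge2\ell_k$ define

$$a(z)=\min\Big\{1,\ \frac4\rho\,d_k\big(z,\{z':|z'-x|\ge2\rho\}\big)\Big\}.\tag{12}$$

By Lemma 5, $a=1$ on $Q(x,\rho)$. Also $a=0$ for $|z-x|\ge2\rho$, $|\nabla a|\le4/\rho$, and $a$ is constant on every island box of an earlier stage.

Stage $k$ treats the islands in the lexicographic order of their centers. For an island with center $x$, list the powers of two in $[2\ell_k,b_k^7]$. Freeze and pin the box around $x$ whose radius is the first of them. Then apply Lemma 4 with (12) to the successive pairs $Q(x,\rho)\subset Q(x,2\rho)$, and stop at the first success. At least $\frac12\log_2b_k$ attempts are available.

The hypotheses of Lemma 4 follow from two facts, which hold at the start of stage $k$:

- Every pinned site is within $\ell_k$ of $\mathcal D_k$.
- Every frozen edge lies in an earlier island box or in $Q(z,1)$ for some $z\in\mathcal D_k$.

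Both are true for $k=0$. The separation $b_k^8$ ensures that all pins in an island's box lie in its first frozen box. It also ensures that the other frozen edges there have $d_k$-length zero, so that $a\in\Gamma$. A success removes these pins. After repeated failure they lie within $b_k^7\le\ell_{k+1}$ of a site of $\mathcal D_{k+1}$. Thus both facts pass to the next stage.

Softness is controlled by the original noise. The variables $\chi_e=(1-|Z_e|/R)^{-2}$ are independent. Their common law does not depend on $R$ and has a finite moment of order $q/2$. Call a box *calm* if the mean of $\chi_e$ over its edges is at most $2\mathbb E\chi_e$. The Marcinkiewicz–Zygmund inequality gives

$$\mathbb P(Q(x,\rho)\text{ is not calm})\le C\rho^{-q/2}.\tag{13}$$

If $Q(x,2\rho)$ is calm and the function (12) belongs to $\Gamma$, then $J\le C/R^2$. For large $R$ it is therefore soft.

We run the stages $k<K$, where $K$ is defined by $\ell_K\le\sqrt r<\ell_{K+1}$.

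**Lemma 6.** *For $x\in Q(0,10r)$ and $k\le K$, $\mathbb P(x\in\mathcal D_k)\le b_k^{-\gamma}$.*

*Proof.* Let $\mathcal R_k(x)$ be the event that some box $Q(x,\rho)$, with $\rho$ a power of two in $[2\ell_k,b_k^7]$, is not calm. Let $\mathcal S_k(x)$ be the event that $x$ is the center of a stage-$k$ island whose attempts are all soft failures. We regard both events as located in $Q(x,b_k^7)$.

By (13), $\mathbb P(\mathcal R_k(x))\le Cb_k^{-3q}$, and such events with disjoint locations are independent. By Lemma 4 and successive conditioning, any prescribed family of events $\mathcal S_k(x)$ occurs with probability at most the product of the numbers

$$(2/M)^{\frac12\log_2b_k}=b_k^{-3q}.$$

Define a *certificate* for $(x,0)$ to be the event $x\in\mathcal D_0$. A certificate for $(x,k+1)$ is either of the following:

- a single event $\mathcal R_k(x')$ or $\mathcal S_k(x')$ with $|x'-x|\le\ell_k$;
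- the union of certificates for $(x,k)$ and $(z,k)$, where $\ell_k/2<|z-x|\le2b_k^8$.

If $x\in\mathcal D_k$, all events of some certificate for $(x,k)$ occur. Indeed, a site of $\mathcal D_{k+1}$ either belongs to an island on which every attempt failed, or belongs to no island. In the second case $\mathcal D_k\cap Q(x,\ell_k/2)$ is not an island, which supplies $z$.

By induction, a certificate for $(x,k)$ is located within $\ell_k/4$ of $x$. Its events therefore have disjoint locations, all inside $\Lambda$. Its probability is at most each of the three product bounds: (10) for the defects, and the two bounds above. It is therefore at most their geometric mean.

Summing over certificates gives $\mathbb P(x\in\mathcal D_k)\le\sigma_k$, where

$$\sigma_0=(2\varepsilon)^{1/3},\qquad\sigma_{k+1}=25b_k^{16}\sigma_k^2+Cb_k^{12-q}.$$

Recall that $\gamma\ge54$ and $q=2\gamma+14$. For large $b_0$, the bound $\sigma_k\le b_k^{-\gamma}$ implies $\sigma_{k+1}\le b_k^{-3\gamma/2}$. For small $\varepsilon$ it holds at $k=0$. ∎

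We can now prove the theorem, beginning with the string correlation. Let $\mathcal G$ be the event that $\mathcal D_K$ misses $Q(0,10r)$. Since $b_K>r^{1/18}$, Lemma 6 gives $\mathbb P(\mathcal G^c)\le Cr^{-p}$. On $\mathcal G$, the box $Q(0,9r)$ has no pinned site, and its frozen edges have $d_K$-length zero.

Let $a_1,\dots,a_{\mathcal N}$ be the functions (12) with $x=0$, $k=K$, and $\rho$ running through the powers of two in $[2\ell_K,r/4]$. For large $r_0$ we have $\mathcal N\ge\frac13\log_2r$. On $\mathcal G$ these functions belong to $\Gamma$. By (13) they are all soft, except on an event of probability $C\ell_K^{-q/2}\le Cr^{-p}$. We take $r_0$ so large that the two exceptional probabilities total less than $1/10$.

Condition on $\mathcal F$ and on $u$ modulo $\sum_i\mathbb Za_i$. The gradients of the $a_i$ have disjoint supports, so the coordinates $t_i$ are independent, with laws $G_i$ as in Lemma 3. The observable in (1) is

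$$m_0m_r(-1)^{n_{r-1,0}-n_{-1,0}}.$$

By (II), it equals $(-1)^{\sum_it_i}$ times a constant of modulus at most $S^2$. An alternating sum of a unimodal sequence over an interval is at most twice its largest term. Hence

$$\Big|\sum_{t\text{ soft}}(-1)^tG_i(t)\Big|\le\frac2M,\qquad|\mathcal O(r)|\le S^2\big[Cr^{-p}+(2/M)^{\mathcal N}\big].$$

Dropping the factor $m_0m_r$ gives the second bound in (6).

An open interval of length one contains at most one integer. So by Lemma 3, the conditional variance of $t_i$ is at least $\frac14[\mathbb P(a_i\text{ soft}\mid\cdot)-1/M]$. The expectation of this variance, restricted to $\mathcal G$, is at least $1/8$. Since $\sum_{0\le k<r}m_k$ equals a constant minus $\sum_it_i$, we obtain (7).

For the gap, take $r=\lfloor L/100\rfloor$ and use only the outermost function $a_{\mathcal N}$, whose radius satisfies $\rho>r/8$. Put

$$Y=\frac1\rho\sum_{0\le j<\rho}(n_{j+2\rho,0}-n_{j,0})=\sum_j\varphi_jm_j .$$

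The profile $\varphi$ is a trapezoid with $\sum_j(\varphi_{j+1}-\varphi_j)^2=2/\rho$. By (II), adding $a_{\mathcal N}$ to $u$ lowers $Y$ by exactly 1. The preceding variance estimate gives $\operatorname{Var}Y\ge1/8$. The variational principle for the vector $(Y-\langle Y\rangle)\Omega$ then yields

$$\Delta_L\operatorname{Var}Y\le\tfrac12\langle[Y,[H,Y]]\rangle=\tfrac12\sum_j(\varphi_{j+1}-\varphi_j)^2\langle T_j\rangle\le\frac{2\lambda}{\rho}.$$

This proves (4).

It remains to prove (5). Let $m^+$ be the configuration $m$ with $m_0$ raised and $m_r$ lowered by one. Every nonzero matrix element of $S^\pm$ is at least $\sqrt{2S}$. Therefore, in the original variables,

$$(-1)^r\langle S_0^xS_r^x\rangle\ge S\mathcal A,\qquad\mathcal A=\sum_m\Omega(m)\Omega(m^+).\tag{14}$$

The change $m\to m^+$ raises the heights by one on $I_1=\{(j,0):0\le j<r\}$. Let $I_0$ consist of the rest of that row and all sites with $|z|\ge3r$. Let $g(z)\ge\frac12$ be the distance from $z$ to the nearer of the two points $(-\frac12,0)$ and $(r-\frac12,0)$.

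Let $\mathcal G'$ be the event that $\mathcal G$ occurs and that, for every $j<K$, no site of $\mathcal D_j$ has $g\le20\ell_{j+1}$. By Lemma 6,

$$\mathbb P(\mathcal G\setminus\mathcal G')\le C\sum_jb_j^{18-\gamma},$$

so $\mathbb P(\mathcal G')\ge4/5$ for large $b_0$.

We claim that on $\mathcal G'$, for $|z|\le3r$,

$$d_K(z,I_0)+d_K(z,I_1)\ge g(z)/16.\tag{15}$$

One of $I_0,I_1$ is at distance at least $g(z)/4$ from $z$. Indeed, if the nearest points of both sets lie on the row, one of the two endpoints lies between them. Otherwise they are at least $2r$ apart.

Let $k\le K$ be the largest index with $8\ell_k\le g(z)$. On $\mathcal G'$, no island box of stage $k$ or later meets $Q(z,g(z)/4+1)$. By Lemma 5, a path from $z$ has length at least $\frac12(g(z)/4-\ell_k)\ge g(z)/16$ when it first reaches distance $g(z)/4$. If there is no such $k$, that region meets no island box at all, and the length is at least $g(z)/4$. This proves (15).

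On $\mathcal G'$ define

$$a(z)=\frac{d_K(z,I_0)}{d_K(z,I_0)+d_K(z,I_1)} .$$

Then $a\in\Gamma$, $a=1$ on $I_1$ and $a=0$ on $I_0$. An edge with $\nabla a_e\ne0$ has an endpoint $z$ with $|z|<3r$, and (15) gives $|\nabla a_e|\le16/g(z)$. Consequently

$$J_e\le X_e:=\frac{256\,\chi_e}{R^2g(z)^2},\qquad\sum_e\mathbb EX_e\le\frac{C\log r}{R^2},\qquad\sum_e\mathbb EX_e^2\le\frac C{R^4},$$

where the sums run over edges with such an endpoint. For large $R$, Markov's inequality shows that with probability at least $9/10$, all $X_e\le\frac12$ and $q\sum_eX_e\le p^{-1}\log r$. On this event intersected with $\mathcal G'$, (11) gives

$$\sqrt{\frac{W(u+a)}{W(u)}}+\sqrt{\frac{W(u-a)}{W(u)}}\ge2e^{-qJ(u,a)}\ge2r^{-1/p}.\tag{16}$$

Let $\widehat W$ be the normalized conditional density in (I). The expectation of the first term of (16), restricted to $\mathcal G'$, is

$$\mathbb E\Big[1_{\mathcal G'}\int\sqrt{\widehat W(u)\widehat W(u+a)}\,du\Big].$$

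Split the integral according to the spin configuration $m$ at time zero. By (II), the configuration belonging to $u+a$ is $m^+$. The Cauchy–Schwarz inequality and the translation invariance of Haar measure bound the contribution of $m$ by $\Omega(m)\Omega(m^+)$. So the expectation is at most $\mathcal A$.

The same bound holds for the second term. Since (16) holds with probability at least $1/2$, we get $\mathcal A\ge\frac12r^{-1/p}$. With (14), this proves (5) and completes the proof of the theorem. ∎

To summarize, the chain (2) with large integer spin is gapless for $A/S\le D\le S^2/A$. There it has slowly decaying transverse correlations, logarithmic fluctuations of the block magnetization, and no string order along the $z$ axis. It is gapped for $D\ge A'S^2$, so the largest gapless value of $D$ is of order exactly $S^2$. Any gapped phase containing the Heisenberg point must end by $D=A/S$. At fixed $D>0$, increasing the spin thus leads to the XY behavior predicted in [1,9], and not to the gapped phases proposed in [7,8].

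The proof does not decide the case $S=2$, where the evidence for an XY phase remains numerical [10,11,13]. It also leaves open the windows $0\le D<A/S$ and $S^2/A<D<A'S^2$, and it gives bounds on the exponents rather than their values. Field theory suggests that the lower boundary is exponentially small in $S$. Reaching that scale would require control of the staggered magnetization over distances much longer than one cell.
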